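\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\HH}{{\mathsf H}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\ts}{\otimes}
\newcommand{\Om}{\Omega}
\newcommand{\gl}{\mathfrak{gl}}
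\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\pr}{pr}

\title{The optimal vanishing theorem for Schur powers\\ of ample vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the degrees in which ampleness of a vector bundle forces the
adjoint cohomology of a Schur power to vanish. For a nonzero partition
$\lambda$ with at most $r$ parts, set
$\tau_r(\lambda)=\sum_{j=1}^r\max\{\lambda_{\lambda_j+1}-\lambda_j,0\}$.
If $E$ is ample of rank $r$ on an $n$-dimensional projective manifold $X$, then
$H^{n,q}(X,S^\lambda E)=H^{q,n}(X,S^\lambda E)=0$ for $q>\tau_r(\lambda)$.
Conversely, for every $r$, $\lambda$ and $0\le q\le\tau_r(\lambda)$, the first
group is nonzero for some Griffiths-positive bundle. We also prove that
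$H^{p,q}(X,S^\lambda E\ts(\det E)^{n-p})=0$ for $p+q>n+\tau_r(\lambda)$, which
contains the theorems of Demailly and Manivel. As an application, we classify
the Schur powers that are Nakano-positive for all ample bundles.
\end{abstract}

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$ and $E$ an ample
vector bundle of rank $r$ on $X$. For $r=1$, the Kodaira--Akizuki--Nakano
theorem applies to every positive power of $E$. In higher rank the tensor
powers of $E$ split into Schur powers $S^\lambda E$, and the vanishing range
depends on the partition $\lambda$. Griffiths \cite{G} obtained the vanishing
of $H^{n,q}$, $q>0$, for $S^kE\ts\det E$. Demailly \cite{D} extended it to
$S^\lambda E\ts(\det E)^h$, where $h$ is the number of parts of $\lambda$. For
$\Lambda^kE$ the range is $q>r-k$, by Le Potier \cite{LP1,LP2} and Sommese
\cite{So}. Examples of Peternell--Le Potier--Schneider \cite{PLS} and Demailly
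\cite{D} show that the naive generalizations of these theorems fail. Products
of exterior and symmetric powers were treated by Ein--Lazarsfeld \cite{EL} and
Manivel \cite{M}.

There is also an approach through curvature. Berndtsson \cite{B} proved that
$S^kE\ts\det E$ is Nakano-positive. Liu, Sun and Yang \cite{LSY} studied the
Nakano-positivity and dual-Nakano-positivity of such bundles, with vanishing
theorems of types $H^{n,q}$ and $H^{q,n}$ as a goal. The bundle $E$ itself need
not be Griffiths-positive, as was recently shown in \cite{DX,O}.

Laytimi and Nahm \cite{LN1} asked for the optimal vanishing theorem for an
arbitrary partition. They treated hooks in \cite{LN1,LN3}, and gave further
bounds in \cite{LN2,LN4}. In this paper we find the optimal
dimension-independent bound for $H^{n,q}$, for all partitions and all ranks.

For $\lambda=(\lambda_1\ge\dots\ge\lambda_r\ge0)$, with $\lambda_i=0$ for
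$i>r$, define
\begin{equation}\label{tau}
\tau_r(\lambda)=\sum_{j=1}^r\max\{\lambda_{\lambda_j+1}-\lambda_j,\,0\},
\qquad
\sigma(\lambda)=\sum_{i\ge1}\max\{\lambda_i-i+1,\,0\}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $\lambda$ be a nonzero partition with at most $r$ parts.
\begin{enumerate}
\item If $E$ is an ample vector bundle of rank $r$ on a projective manifold $X$
of dimension $n$, then
$$H^{n,q}(X,S^\lambda E)=H^{q,n}(X,S^\lambda E)=0\qquad\text{for }q>\tau_r(\lambda).$$
\item If $0\le q\le\tau_r(\lambda)$ and $n\ge q+\sigma(\lambda)$, there is a
Griffiths-positive, hence ample, bundle $E$ of rank $r$ on a projective
manifold $X$ of dimension $n$ with $H^{n,q}(X,S^\lambda E)\ne0$.
\end{enumerate}
\end{theorem}

\noindent So ample bundles and Griffiths-positive bundles, although they form
different classes, have the same dimension-independent vanishing ranges for
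$H^{n,q}$. The remaining irreducible representations of $GL_r$ admit no such
range. Indeed, if $\lambda=0$ or $\lambda_r<0$, then $H^{n,n}\ne0$ for
$E=A^{\oplus(r-1)}\oplus A^{k}$ with $A$ an ample line bundle and $k\gg0$.

The earlier bounds can be read off from (\ref{tau}). We have
$\tau_r(1^k)=r-k$, the bound of Le Potier and Sommese. The equation
$\tau_r(\lambda)=0$ holds exactly in the cases covered by Demailly's theorem.
For a hook with $h$ parts, $\tau_r(\lambda)=\lambda_1(r-h)$. In general
$\tau_r(\lambda)\le r\lambda_1-|\lambda|$, which is the bound obtained from a
product of exterior powers. The difference can be large: for $r=2d$ and
$\lambda=(k^d,d^{d-1},0)$ with $k\ge d$, the latter bound is $d(k-d+1)$, while
$\tau_r(\lambda)=k$.

The bound is additive in tensor products.

\begin{theorem}\label{several}
Let $E_1,\dots,E_\ell$ be vector bundles of ranks $r_1,\dots,r_\ell$ on $X$, let
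$L$ be a line bundle, and let $\lambda^a$ be a nonzero partition with at most
$r_a$ parts. Assume that all $E_a$ are nef and $L$ is ample, or that all $E_a$
are ample and $L$ is nef. Put $\bS=\bigotimes_aS^{\lambda^a}E_a$. Then
$$H^{n,q}(X,\bS\ts L)=H^{q,n}(X,\bS\ts L)=0\qquad\text{for }q>\sum_a\tau_{r_a}(\lambda^a).$$
For $H^{n,q}$ the bound is always sharp, and it suffices that the $E_a$ be nef
and $L$ be nef and big.
\end{theorem}

\noindent In the other bidegrees the same bound holds after a twist by the
determinant.

\begin{theorem}\label{allpq}
Let $E$ be ample of rank $r$ and $L$ nef, or $E$ nef and $L$ ample. For every
nonzero partition $\lambda$ with at most $r$ parts,
$$H^{p,q}\big(X,S^\lambda E\ts(\det E)^{n-p}\ts L\big)=0\qquad\text{for }p+q>n+\tau_r(\lambda).$$
The same holds for a tensor product of Schur powers of $E$, with the sum of the
numbers $\tau_r$.
\end{theorem}

\noindent Taking factors $S^kE\ts\det E$ and $\Lambda^jE$ gives the main theorem
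of Manivel \cite{M}. Taking $\lambda_r\ge r-1$ gives Demailly's theorem on
tensor powers \cite{D}.

Theorem \ref{main} also shows how far the Nakano-positivity of $S^kE\ts\det E$
extends.

\begin{corollary}\label{nakano}
For a nonzero partition $\lambda$ with at most $r$ parts, the following are
equivalent.
\begin{enumerate}
\item $S^\lambda E$ admits a Nakano-positive metric for every ample $E$ of rank $r$.
\item $S^\lambda E$ admits a Nakano-positive metric for every Griffiths-positive
$E$ of rank $r$.
\item $\tau_r(\lambda)=0$.
\item $\lambda_r\ge\#\{i:\lambda_i>\lambda_r\}$.
\end{enumerate}
\end{corollary}

Following Le Potier, we realize $S^\lambda E$ in the fiberwise Dolbeault
cohomology of a line bundle. Earlier proofs use flag bundles and ample line
bundles. Our fiber is a Kempf collapsing \cite{Ke} onto a variety of complexes,
with one auxiliary Grassmannian for each diagonal hook of $\lambda$. The line
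bundle is only the pull-back of an ample one, so Kodaira--Akizuki--Nakano
vanishing fails for it. By Saito's theory, the failure lies in the image of a
Lefschetz operator. A curvature computation shows that this operator misses
$S^\lambda E$. The examples for sharpness come from resolutions of Schubert
varieties, and extend the Grassmannian examples of \cite{PLS,D}.

We do not decide the degrees $n-\sigma(\lambda)<q\le\tau_r(\lambda)$ in a fixed
dimension $n$. Nor do we claim that the bounds for $H^{q,n}$, or for a fixed
$p<n$, are always sharp. The paper \cite{LN1} mentions a conjectural statement
for $p=n$ motivated by degeneracy loci; we have not been able to compare it
with (\ref{tau}).

\section{Background material}

We write $H^{p,q}(X,F)=H^q(X,\Om_X^p\ts F)$. The bundle of lines in $F^*$ is
$\P(F^*)$, so the direct image of $\sO_{\P(F^*)}(1)$ is $F$. We refer to
\cite{L} for positivity and to \cite{W} for Schur functors. Our convention is
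$S^{(k)}=S^k$ and $S^{(1^k)}=\Lambda^k$. The conjugate of $\lambda$ is
$\lambda'$.

Let $\lambda$ have at most $r$ parts, and let $d$ be the number of its diagonal
boxes. Put
$$m_i=\lambda_i-i+1,\qquad b_i=\lambda_i'-i\quad(1\le i\le d),\qquad b_0=r.$$
Let $\lambda^{(i)}$ be obtained by deleting the first $i-1$ rows and columns of
$\lambda$. For $i\le d$, its first row has length $m_i$ and its first column has
length $b_i+1\le b_{i-1}$. Also $\lambda^{(d+1)}=0$. Exactly $b_{i-1}-b_i-1$ of
the numbers $\lambda_1,\dots,\lambda_r$ equal $i-1$, and
$\lambda_i-i+1\le0$ for $i>d$. Hence
\begin{equation}\label{hooks}
\tau_r(\lambda)=\sum_{i=1}^dm_i(b_{i-1}-b_i-1),\qquad\sigma(\lambda)=\sum_{i=1}^dm_i.
\end{equation}

For vector spaces $V$ and $A$, the Cauchy formula reads
$$\Lambda^k(V\ts A)=\bigoplus_{|\alpha|=k}\Sigma_\alpha,\qquad
\Sigma_\alpha=S^\alpha V\ts S^{\alpha'}A.$$
We denote by $\Delta:\Lambda^kF\to\Lambda^{k-1}F\ts F$ the comultiplication.

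\begin{lemma}\label{comult}
If $\Sigma_\alpha\ne0$ and $\beta$ is obtained from $\alpha$ by removing a
corner box, then the component $\Sigma_\alpha\to\Sigma_\beta\ts(V\ts A)$ of
$\Delta$ is nonzero.
\end{lemma}
\begin{proof}
In bases $v_i$ and $a_j$, the highest weight vector of $\Sigma_\alpha$ is
$w_\alpha=\bigwedge_{(i,j)\in\alpha}v_i\ts a_j$. Contracting the last factor of
$\Delta w_\alpha$ with the dual basis vector of the removed box gives
$\pm w_\beta$.
\end{proof}

We use Bott's theorem in the following form (\cite{W}, Section 4.1). Let $\pi$
be the projection of a Grassmann bundle with tautological sequence
$0\to U\to\pi^*\sW\to V\to0$, and let $\varrho=(\operatorname{rk}\sW-1,\dots,1,0)$.
If $(\alpha,\beta)+\varrho$ has a repeated entry, then
$R\pi_*(S^\alpha V\ts S^\beta U)=0$. Otherwise this complex is $S^\mu\sW[-l]$,
where $\mu+\varrho$ is the decreasing rearrangement of $(\alpha,\beta)+\varrho$
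and $l$ is the number of inversions.

\begin{lemma}\label{cover}
Let $L$ be a line bundle on a projective manifold $X$.
\begin{enumerate}
\item For $k\ge1$ there is a finite surjection $f:X'\to X$ from a projective
manifold such that $f^*L$ is a $k$-th power. For every vector bundle $F$, the
map $H^{p,q}(X,F)\to H^{p,q}(X',f^*F)$ is injective.
\item If $L$ is nef and big, there are a generically finite surjection
$f:X'\to X$ from a projective manifold and an ample line bundle $A$ on $X'$
such that $H^{n,q}(X,F\ts L)$ embeds in $H^{n,q}(X',f^*F\ts A)$ for every vector
bundle $F$ and every $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take a Bloch--Gieseker covering (\cite{L}, Theorem 4.1.10). Injectivity
follows from $f_*f^*=\deg f$.

(2) There is a modification $\mu:X_1\to X$, with $X_1$ smooth and projective,
and an effective $\Q$-divisor $D$ with simple normal crossing support and
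coefficients less than $1$, such that $\mu^*L-D$ is ample. By Kawamata's
covering theorem (\cite{KMM}, Theorem 1-1-1), there is a finite surjection
$h:X'\to X_1$ from a projective manifold such that $A=h^*(\mu^*L-D)$ is
integral and $K_{X_1}\ts\mu^*L$ is a direct summand of $h_*(K_{X'}\ts A)$.
Conclude by $R\mu_*K_{X_1}=K_X$ and the projection formula.
\end{proof}

Finally we recall three theorems of Saito. Let $g:Y\to M$ be a morphism of
projective manifolds, and $\eta$ the first Chern class of a $g$-ample line
bundle. Consider $\sK=g_*\Q_Y^H[\dim Y]$ in the derived category of mixed Hodge
modules on $M$. Let $\sK^j$ be its cohomology modules and
$\eta:\sK(-1)[-2]\to\sK$ the Lefschetz morphism.
\begin{enumerate}
\item[(S1)] The map $\eta^j:\sK^{-j}(-j)\to\sK^j$ is an isomorphism for $j>0$,
and $\sK\cong\bigoplus_j\sK^j[-j]$ (\cite{S1}, Theorem 5.3.1; \cite{S2},
Section 4.5).
\item[(S2)] The functor $\gr^F_{-m}\DR$ commutes with proper direct images
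(\cite{S1}, 2.3.7). It therefore takes $\sK$ to $Rg_*\Om^m_Y[\dim Y-m]$. Up to a
nonzero constant, it takes the Lefschetz morphism to cup product with
$\eta\in H^1(Y,\Om_Y^1)$.
\item[(S3)] If $\sL$ is ample on $M$, then
$H^i(M,\gr^F_{-m}\DR(\sK^j)\ts\sL)=0$ for $i>0$ and all $j,m$ (\cite{S2},
Proposition 2.33).
\end{enumerate}

\begin{lemma}\label{saito}
For every $m$ there is an endomorphism $\Pi$ of $Rg_*\Om_Y^m$ in the derived
category of $M$ with the following properties.
\begin{enumerate}
\item $\Pi$ factors through $\eta:Rg_*\Om_Y^{m-1}[-1]\to Rg_*\Om_Y^m$.
\item $\Pi$ induces the identity on $H^{m,i}(Y,g^*\sL)$ if $\sL$ is ample and
$m+i>\dim Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a splitting as in (S1) that induces the identity on cohomology modules.
For $j>0$, replace the inclusion of $\sK^j[-j]$ by the composite
$$\sK^j[-j]\xrightarrow{(\eta^j)^{-1}}\sK^{-j}(-j)[-j]\longrightarrow
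\sK(-j)[-2j]\xrightarrow{\ \eta^j\ }\sK.$$
This still induces the identity on $\sK^j$, so we obtain a new splitting. Its
projector onto the summands with $j>0$ factors through $\eta$. Let $\Pi$ be the
endomorphism induced by this projector through (S2). The $j$-th summand
contributes $H^{m+i-\dim Y-j}(M,\gr^F_{-m}\DR(\sK^j)\ts\sL)$ to
$H^{m,i}(Y,g^*\sL)$. By (S3) this is zero if $j\le0$ and $m+i>\dim Y$.
\end{proof}

\section{Cohomology formulas}

Fix a nonzero partition $\lambda$ with at most $r$ parts. For $1\le i\le d$,
let $W_i$ be a Hermitian vector space of dimension $m_i+b_i$. Let $G_i$ be the
Grassmannian with tautological sequence
$$0\to U_i\to W_i\ts\sO\to V_i\to0,\qquad
\operatorname{rk}U_i=m_i,\quad\operatorname{rk}V_i=b_i.$$
If $b_d=0$, then $G_d$ is a point. Put
$$B=\prod_iG_i,\qquad e=\dim B=\sum_im_ib_i,\qquad\Gamma=\prod_iGL(W_i).$$

\subsection{Invariant forms}

The stabilizer of a point of $B$ has Levi quotient
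$\Gamma_0=\prod_iGL(U_i)\times GL(V_i)$. We use the same letter for a
representation of $\Gamma_0$ and for the associated homogeneous bundle. For
instance $\Om=\Om_B^1=\bigoplus_iU_i\ts V_i^*$. A smooth form is called
\emph{invariant} if it is fixed by the product of the unitary groups of the
$W_i$. The next lemma is classical; compare \cite{Ko}.

\begin{lemma}\label{invariant}
For a representation $\sF$ of $\Gamma_0$, every invariant $\sF$-valued form is
$\bar\partial$-closed, and
$$H^{a,b}(B,\sF)^\Gamma=\{\text{invariant $\sF$-valued $(a,b)$-forms}\}
=\Hom_{\Gamma_0}(\Lambda^b\Om,\Lambda^a\Om\ts\sF).$$
\end{lemma}
\begin{proof}
We may assume that $a=0$ and $\sF$ is irreducible. By averaging, the left side
is the cohomology of the complex of invariant forms. The metric identifies
$\overline{T_B}$ with $\Om$, which gives the second equality. The central
element of $\Gamma_0$ that acts by $t$ on all $U_i$ and trivially on all $V_i$
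acts on $\Lambda^b\Om$ by $t^b$. So the complex has at most one nonzero term.
\end{proof}

We write $\Theta$ for Chern curvature forms. The next lemma concerns a single
factor $G=G_i$, and we omit the index.

\begin{lemma}\label{detect}
Let $\sS=S^\gamma V\ts S^{\gamma'}U^*$, and let $u$ be an invariant
$\sS$-valued form on $G$ of holomorphic degree $\dim G-1$. Suppose that
$(1\ts\phi(\Theta_{U^*}))\wedge u=0$ for every $GL(U)$-equivariant linear map
$\phi:\gl(U^*)\to\End(S^{\gamma'}U^*)$. Then $u=0$.
\end{lemma}
\begin{proof}
We may assume $\dim G>0$. Put $k=|\gamma|$. By the action of the center of
$GL(U)$, the form $u$ has type $(\dim G-1,\dim G-k-1)$. Under the wedge
product, the space of such invariant forms is dual to the space
$$J=\Hom_{\Gamma_0}(\Lambda^{k+1}\Om,\sS^*\ts\Om)$$
of invariant $\sS^*$-valued $(1,k+1)$-forms. Let $\omega$ be the invariant
$\sS^*$-valued $(0,k)$-form given by the Cauchy projection
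$\Lambda^k\Om\to\sS^*$. By hypothesis $u$ pairs to zero with all the forms
$(1\ts\phi(\Theta_{U^*}))^{\mathrm t}\wedge\omega$, where $\mathrm t$ denotes
the transpose. It suffices to show that these forms span $J$.

In the standard matrix coordinates $z_{\mu a}$ centered at a point of $G$, the
entries of $\Theta_{U^*}$ at that point are
$\sum_\mu dz_{\mu a}\wedge d\bar z_{\mu a'}$. Thus $\Theta_{U^*}$, viewed as a
map
$$\gl(U^*)^*\to\Om\ts\overline\Om=\End(U\ts V^*),$$
is an equivariant isomorphism onto $\End(U)\ts1$. The forms in question are
therefore exactly the composites
\begin{equation}\label{composite}
\Lambda^{k+1}\Om\xrightarrow{\Delta}\Lambda^k\Om\ts\Om\longrightarrow
\sS^*\ts\Om\xrightarrow{\ \tilde\phi\ }\sS^*\ts\Om.
\end{equation}
Here $\tilde\phi$ is an arbitrary equivariant endomorphism of
$S^{\gamma'}U\ts U$, tensored with the identity of $S^\gamma V^*\ts V^*$.

By the Cauchy and Pieri formulas, $J$ has one basis vector for each nonzero
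summand $S^\delta V^*\ts S^{\delta'}U$ of $\Lambda^{k+1}\Om$ with
$\delta\supset\gamma$, namely a map supported on that summand. Take for
$\tilde\phi$ the projector onto $S^{\delta'}U$. Then (\ref{composite}) is
supported on that summand, and it is nonzero by Lemma \ref{comult}.
\end{proof}

The following lemma is the reason for choosing the rank of $U_i$ equal to the
length of the first row of $\lambda^{(i)}$.

\begin{lemma}\label{linear}
Let $\alpha$ be a partition of $k\ge1$ with $\alpha_1=\dim A$ and
$\alpha_1'\le\dim V$. Put $F=V\ts A$, and let $\pr:\Lambda^kF\to\Sigma_\alpha$
be the projection. For every equivariant $\phi:\gl(A)\to\End(S^{\alpha'}A)$
there are equivariant linear maps $\psi:\Lambda^{k-1}F\ts F\to\Sigma_\alpha$ and
$\phi':\gl(V)\to\End(\Sigma_\alpha)$ such that
$$\psi\circ\big(1\ts(x+y)\big)\circ\Delta=\big(\phi'(x)+1\ts\phi(y)\big)\circ\pr$$
for all $x\in\gl(V)$ and $y\in\gl(A)$, acting on the last factor $F$.
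\end{lemma}
\begin{proof}
For any equivariant $\psi$, the map $\psi(1\ts x)\Delta$ commutes with $GL(A)$
and the map $\psi(1\ts y)\Delta$ commutes with $GL(V)$. So both factor through
$\pr$. This defines $\phi'$, and it remains to realize every $\phi$.

Let $\beta$ be $\alpha$ minus a corner. Choose equivariant inclusions
$$j_V:S^\alpha V\to S^\beta V\ts V,\qquad j_A:S^{\alpha'}A\to S^{\beta'}A\ts A,$$
with equivariant left inverses $p_V$ and $p_A$. By Pieri's formula and Lemma
\ref{comult}, the $\beta$-component of $\Delta|_{\Sigma_\alpha}$ is
$c\,j_V\ts j_A$ with $c\ne0$. Take $\psi=c^{-1}p_V\ts p_A$ on
$\Sigma_\beta\ts F$, and $\psi=0$ on the other summands. This realizes
$\phi_\beta(y)=p_A(1\ts y)j_A$.

Equivariant maps $\phi$ correspond to equivariant endomorphisms of
$S^{\alpha'}A\ts A^*$. Under this correspondence $\phi_\beta$ is a nonzero map
factoring through $S^{\beta'}A$. Since $\alpha'$ has exactly $\dim A$ nonzero
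parts, Pieri's formula gives $S^{\alpha'}A\ts A^*=\bigoplus_\beta S^{\beta'}A$,
with no other summand. Hence the $\phi_\beta$ span the space of all $\phi$.
\end{proof}

\subsection{A variety attached to a partition}

Put $V_0=\C^r$, a trivial bundle on $B$ with its $GL_r$-action. Define
$$F_i=V_{i-1}\ts U_i^*,\qquad F=\bigoplus_{i=1}^dF_i,\qquad\rho:Z=\P(F^*)\to B.$$
The bundle $F$ is a quotient of the trivial bundle with fiber
\begin{equation}\label{R}
R=(V_0\ts W_1^*)\oplus\bigoplus_{i=2}^d(W_{i-1}\ts W_i^*).
\end{equation}
So $Z\subset\P(R^*)\times B$. Its image in $\P(R^*)$ consists of complexes
$V_0\to W_1\to\dots\to W_d$.

Set $k_i=|\lambda^{(i)}|$, $N=\sum_ik_i$, and
$$P=e+N-1,\qquad Q=e-N+\sum_im_i.$$
Since $\dim Z=e-1+\sum_im_ib_{i-1}$, formula (\ref{hooks}) gives
\begin{equation}\label{defect}
\dim Z-P-Q=\tau_r(\lambda).
\end{equation}
Let $\chi=\bigotimes_i\det W_i$, a character of $\Gamma$. Let $\eta$ be the
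first Chern class of the ample line bundle $\bigotimes_i\det U_i^*$ on $B$. The
spaces
$$\HH^{a,b}=H^{a,b}\big(Z,\sO_Z(N)\ts\chi\big)^\Gamma$$
are representations of $GL_r$.

\begin{theorem}\label{corner}
\begin{enumerate}
\item $\HH^{a,b}=0$ if $a>P$ or $b>Q$.
\item $\HH^{P,Q}=S^\lambda V_0$, and $\HH^{P,b}=0$ for $b\ne Q$.
\item The map $\eta:\HH^{P-1,Q-1}\to\HH^{P,Q}$ is zero.
\end{enumerate}
\end{theorem}
\begin{proof}
\textbf{(1)} By Bott's formula on projective space, $\Om^s_{Z/B}(N)$ has no
higher direct images. Its direct image is $S^{(N-s,1^s)}F$ for $s<N$, and is
zero for $s\ge N$. Thus $R\rho_*\Om_Z^a(N)$ is a bundle with an equivariant
filtration whose quotients are
$$\Om_B^j\ts S^{(N-s,1^s)}F,\qquad j+s=a,\quad j\le e,\quad s\le N-1.$$
There are none if $a>P$. After the twist by $\chi$, the central element used in
Lemma \ref{invariant} acts on such a quotient with weight $j-N+\sum m_i\le Q$.
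Invariant cohomology can occur only in that degree.

\medskip\noindent
\textbf{(2)} For $a=P$ the only quotient is $K_B\ts\Lambda^NF$, so only $b=Q$
can occur. By Lemma \ref{invariant},
$$\HH^{P,Q}=\Hom_{\Gamma_0}\big(\Lambda^\bullet T_B,\ \Lambda^NF\ts\chi\big).$$
By the Cauchy formula, the summands of $\Lambda^\bullet T_B$ are
$\bigotimes_iS^{\gamma^i}V_i\ts S^{(\gamma^i)'}U_i^*$. Those of
$\Lambda^NF\ts\chi$ are
\begin{equation}\label{summands}
S^{\alpha^1}V_0\ts\bigotimes_{i=1}^d
\Big(S^{\alpha^{i+1}}V_i\ts\det V_i\ts S^{(\alpha^i)'}U_i^*\ts\det U_i\Big),
\end{equation}
where $\sum|\alpha^i|=N$ and $\alpha^{d+1}=0$. They match if and only if
$$\gamma^i=\alpha^{i+1}+(1^{b_i}),\qquad(\alpha^i)'=(\gamma^i)'+(1^{m_i})
\qquad\text{for all }i.$$
That is, $\alpha^i$ arises from $\alpha^{i+1}$ by adding a column of length
$b_i$ and then a row of length $m_i$. By descending induction there is exactly
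one solution: $\alpha^i=\lambda^{(i)}$, and $\gamma^i$ is $\lambda^{(i)}$
without its first row. This proves (2). We call the corresponding summand
(\ref{summands}) the \emph{main summand}. It equals
$$S^\lambda V_0\ts\bigotimes_i\sS_i,\qquad\sS_i=S^{\gamma^i}V_i\ts S^{(\gamma^i)'}U_i^*.$$

\medskip\noindent
\textbf{(3)} Let $\sE^a$ be the sheaf on $B$ of holomorphic $a$-forms on the
total space of $F^*$ that have weight $N$ under scaling of the fibers. Then
$\rho_*\Om_Z^a(N)\subset\sE^a$ is the kernel of the contraction $\iota$ with
the Euler field. Since $\iota d+d\iota=N$, the map
$\iota:\sE^{a+1}\to\rho_*\Om_Z^a(N)$ has the $\C$-linear equivariant section
$d/N$. So it is surjective on invariant cohomology. It also commutes with
$\eta$ up to sign. It therefore suffices to show that
$$\eta:H^{Q-1}(B,\sE^P\ts\chi)^\Gamma\to H^Q(B,\sE^{P+1}\ts\chi)^\Gamma$$
is zero.

We have $\sE^{P+1}=K_B\ts\Lambda^NF$ and an exact sequence
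\begin{equation}\label{extension}
0\to K_B\ts\Lambda^{N-1}F\ts F\to\sE^P\to\Om_B^{e-1}\ts\Lambda^NF\to0.
\end{equation}
Regard a local holomorphic section $s$ of $F$ as a function on $F^*$, and let
$\nabla$ be the Chern connection of $F$. The forms $ds-\nabla s$ give a smooth
splitting of (\ref{extension}), and $\bar\partial(ds-\nabla s)=-\Theta_Fs$. So,
up to sign, the connecting map is $u\mapsto(1\ts\Theta_F)\wedge\Delta u$.

Take a class in $H^{Q-1}(B,\sE^P\ts\chi)^\Gamma$. By Lemma \ref{invariant}, its
image in the quotient of (\ref{extension}) is an invariant $(e-1,Q-1)$-form $u$
with values in $\Lambda^NF\ts\chi$, and
\begin{equation}\label{relation}
(1\ts\Theta_F)\wedge\Delta u=0
\end{equation}
holds as an identity of forms. Represent $\eta$ by an invariant form. We must
show that $\eta\wedge u=0$. By the proof of (2), only the main summand carries
nonzero invariant forms of holomorphic degree $e$. So it suffices to show that
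the component $v$ of $u$ in the main summand is zero.

Write $v=v_1+\dots+v_d$, where $v_i$ has holomorphic degree $\dim G_i-1$ along
$G_i$ and top holomorphic degree along the other factors. A $(1,1)$-form pulled
back from $G_i$ annihilates $v_j$ for $j\ne i$. We prove $v_i=0$ by increasing
induction on $i$.

Take the component of (\ref{relation}) in
$(\Lambda^{k_i-1}F_i\ts F_i)\ts\bigotimes_{j\ne i}\Lambda^{k_j}F_j\ts\chi$. For
$j\ne i$, project $\Lambda^{k_j}F_j$ to $\Sigma_{\lambda^{(j)}}$. To the first
factor apply Lemma \ref{linear}, with $V=V_{i-1}$, $A=U_i^*$ and
$\alpha=\lambda^{(i)}$. Since $\Theta_{F_i}=\Theta_{V_{i-1}}+\Theta_{U_i^*}$,
for every equivariant $\phi$ we obtain
$$\phi'(\Theta_{V_{i-1}})\wedge v_{i-1}+\phi(\Theta_{U_i^*})\wedge v_i=0.$$
For $i=1$ the first term is absent, because $V_0$ is flat. For $i>1$ it is zero
by induction. Hence $\phi(\Theta_{U_i^*})\wedge v_i=0$ for all $\phi$.

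The bundles $S^{(\lambda^{(i)})'}U_i^*$ and $S^{(\gamma^i)'}U_i^*$ differ by
$\det U_i$, so they have the same endomorphisms. Moreover, the space of
invariant forms with values in the main summand is the tensor product of
$S^\lambda V_0$ with the spaces of invariant $\sS_j$-valued forms on the $G_j$.
Lemma \ref{detect}, applied in the $i$-th factor, gives $v_i=0$.
\end{proof}

\section{Vanishing theorems of types $H^{n,q}$ and $H^{q,n}$}

We use the notation of Theorem \ref{several}, and put
$\tau=\sum_a\tau_{r_a}(\lambda^a)$ and $H=\prod_aGL_{r_a}$. Let $\sA$ be the
Atiyah bundle of the principal $H$-bundle of frames of $E_1,\dots,E_\ell$. Its
local sections are the $H$-invariant vector fields on that bundle, and there is
an exact sequence
\begin{equation}\label{atiyah}
0\to\bigoplus_a\End E_a\to\sA\to T_X\to0.
\end{equation}
Since $\Om^p_X=K_X\ts\Lambda^{n-p}T_X$, we obtain a surjection
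$$\varpi_p:K_X\ts\Lambda^{n-p}\sA\ts\bS\ts L\longrightarrow\Om_X^p\ts\bS\ts L.$$
All our vanishing theorems come from the next statement.

\begin{theorem}\label{zero}
If the $E_a$ are nef and $L$ is ample, then $H^q(X,\varpi_p)=0$ for
$p+q>n+\tau$.
\end{theorem}
\begin{proof}
\textbf{Step 1: the fibration.} Perform the construction of Section 3 for each
$(r_a,\lambda^a)$. From now on, $Z$, $B$ and $\Gamma$ denote the products of the
resulting objects. The line bundle on $Z$ is the exterior tensor product, and
$P$, $Q$ and $\eta$ are the sums. Then $\dim Z-P-Q=\tau$ by (\ref{defect}).

By the K\"unneth formula, Theorem \ref{corner} still holds, with
$\HH^{P,Q}=\bigotimes_aS^{\lambda^a}\C^{r_a}$. For part (3), note that the
$a$-th term of $\eta$ can reach $\HH^{P,Q}$ only through the zero map of
Theorem \ref{corner}(3) in the $a$-th factor.

Let $\pi:Y\to X$ be the bundle with fiber $Z$ associated with the frame bundle.
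Let $M\to X$ be the associated bundle with fiber $\prod_a\P(R_a^*)$, where
$R_a$ is given by (\ref{R}). Then $Y\subset M\times B$, so $\eta$ is relatively
ample for the projection $g:Y\to M$.

The bundle associated with $R_a$ is a direct sum of copies of $E_a$ and
$\sO_X$, so it is nef. Thus $\bigotimes_a\sO(N_a)$ is nef on $M$ and ample over
$X$. Its tensor product $\sL$ with the pull-back of $L$ is therefore ample on
$M$. Put $\sM=g^*\sL$. The group $\Gamma$ acts on $Y$ over $X$, and we twist its
natural action on $\sM$ by the characters $\chi$.

\medskip\noindent
\textbf{Step 2: the direct images.} Since $\Gamma$ is reductive and acts
trivially on $X$, the invariant part
$$C^m=\big(R\pi_*(\Om_Y^m\ts\sM)\big)^\Gamma$$
is a direct summand of $R\pi_*(\Om_Y^m\ts\sM)$ in the derived category of $X$.
Over an open set on which the $E_a$ are trivialized, $Y$ is a product, and the
cohomology sheaves are
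\begin{equation}\label{local}
\sH^b(C^m)=\bigoplus_j\Om_X^{m-j}\ts\HH^{j,b}\ts L.
\end{equation}
In this description $\eta$ acts through the maps $\HH^{j,b}\to\HH^{j+1,b+1}$. By
Theorem \ref{corner}, $C^m$ has no cohomology in degrees above $Q$, and
\begin{equation}\label{top}
C^{n+P}=K_X\ts\bS\ts L\,[-Q].
\end{equation}

Take $m=p+P$ and put $\sF=\Om_X^p\ts\bS\ts L$. Filter $\Om_Y^m$ by the number of
differentials coming from $X$. This induces the filtration of (\ref{local}) by
$j$. So the sum of the terms with $j<P$ does not depend on the trivialization,
and for $b=Q$ the quotient by it is $\sF$. We obtain a morphism
$$\epsilon:C^m\longrightarrow\sH^Q(C^m)[-Q]\longrightarrow\sF[-Q].$$
By (\ref{local}) and Theorem \ref{corner}(3), the composite map of sheaves
\begin{equation}\label{kills}
\sH^{Q-1}(C^{m-1})\xrightarrow{\ \eta\ }\sH^Q(C^m)\xrightarrow{\ \epsilon\ }\sF
\end{equation}
is zero.

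\medskip\noindent
\textbf{Step 3: $\epsilon$ is zero on $H^{q+Q}$.} Let $\Pi$ be given by Lemma
\ref{saito}. Tensor it with $\sL$, push it forward to $X$, and compose with the
inclusion of $C^m$ and the projection onto $C^m$. This gives an endomorphism
$\Pi'$ of $C^m$. We do not need $\Pi$ to be equivariant.

On cohomology sheaves, $\eta$ commutes with the projection onto invariants.
Hence the image of $\sH^Q(\Pi')$ lies in $\eta\,\sH^{Q-1}(C^{m-1})$. By
(\ref{kills}), $\epsilon\circ\Pi'$ is zero on $\sH^Q$. Since $C^m$ has no
cohomology above degree $Q$,
$$\Hom(C^m,\sF[-Q])=\Hom(\sH^Q(C^m),\sF).$$
So $\epsilon\circ\Pi'=0$ in the derived category.

If $p+q>n+\tau$, then $m+q+Q>n+\dim Z=\dim Y$. By Lemma \ref{saito}(2), $\Pi'$ is
then the identity on $H^{q+Q}(X,C^m)$. Therefore
$\epsilon:H^{q+Q}(X,C^m)\to H^q(X,\sF)$ is zero.

\medskip\noindent
\textbf{Step 4: $\varpi_p$ factors through $\epsilon$.} A local section of $\sA$
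induces a $\Gamma$-invariant vector field on the associated bundle $Y$. This
defines a map $\pi^*\sA\to T_Y$. Contraction of forms then gives a morphism
$$\Lambda^{n-p}\sA\ts C^{n+P}\longrightarrow C^{p+P}.$$
By (\ref{top}), its composite with $\epsilon$ is a map of sheaves placed in
degree $Q$, so we can compute it in a local trivialization. There
$\sA=T_X\oplus(\operatorname{Lie}H\ts\sO_X)$. Contraction with an element of
$\operatorname{Lie}H$ lowers the degree along $Z$, so $\epsilon$ annihilates
all terms that involve one. The composite is therefore $\pm\varpi_p[-Q]$. Step
3 now proves the theorem.
\end{proof}

\begin{proof}[Proof of the vanishing statements in Theorems \ref{main} and \ref{several}]
Suppose first that the $E_a$ are nef and $L$ is ample. The map $\varpi_n$ is the
identity. The map $H^n(X,\varpi_p)$ is surjective, because
$H^{n+1}(X,\ker\varpi_p)=0$. So both vanishings follow from Theorem \ref{zero}.
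For $H^{n,q}$, Lemma \ref{cover}(2) extends the result to nef and big $L$.

Now suppose that the $E_a$ are ample and $L$ is nef. Fix an ample line bundle
$A$. The $\Q$-twists $E_a\langle-\frac1kA\rangle$ are ample for large $k$
(\cite{L}, Section 6.2). By Lemma \ref{cover}(1), we may pass to a finite
covering on which $A=A_1^k$. There we apply the first case to the bundles
$E_a\ts A_1^{-1}$ and the ample line bundle $L\ts A_1^{\sum|\lambda^a|}$.
\end{proof}

\section{Sharpness of the bound}

The examples are towers of Grassmann bundles. They are resolutions of Schubert
varieties of the kind considered in \cite{Z}.

\begin{proposition}\label{tower}
Let $r\ge0$, let $\lambda$ have at most $r$ parts, and let $m\ge\lambda_1$.
There are a projective manifold $X$ of dimension
$\tau_r(\lambda)+\sigma(\lambda)$ and an exact sequence of vector bundles
$$0\to U\to\sO_X^{m+r}\to E\to0,\qquad\operatorname{rk}E=r,$$
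such that the induced map to the Grassmannian is birational onto its image, and
$$H^{\tau_r(\lambda)}(X,K_X\ts S^\lambda E\ts\det E)\cong\C.$$
\end{proposition}
\begin{proof}
We use induction on $d$. If $\lambda=0$, take a point. Otherwise we may assume
$m=\lambda_1$, since $m$ can be increased by adding trivial summands to $U$. Put
$b=\lambda_1'-1$ and $s=r-b\ge1$. By (\ref{hooks}),
\begin{equation}\label{recursion}
\tau_r(\lambda)=m(s-1)+\tau_b(\lambda^{(2)}),\qquad
\sigma(\lambda)=m+\sigma(\lambda^{(2)}).
\end{equation}
Let $0\to U_1\to\sO_{X_1}^{m+b}\to E_1\to0$ be the sequence given by induction
for $(b,\lambda^{(2)},m)$. Put $\sW=U_1\oplus\sO_{X_1}^s$. Let $\pi:X\to X_1$ be
the Grassmann bundle with tautological sequence
$$0\to U\to\pi^*\sW\to V\to0,\qquad\operatorname{rk}U=m,\quad\operatorname{rk}V=s.$$
Its relative dimension is $ms$, so $X$ has the required dimension. The bundle
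$E=\sO_X^{m+b+s}/U$ fits in an exact sequence
$$0\to V\to E\to\pi^*E_1\to0.$$
At a general point, $U_1$ is the image of $U$ under the projection to
$\C^{m+b}$. So the map to the Grassmannian is birational onto its image.

The bundle $S^\lambda E$ is filtered with quotients
$S^\alpha V\ts\pi^*S^{\lambda/\alpha}E_1$, where $\alpha\subset\lambda$. We have
$K_{X/X_1}=(\det V)^{-m}\ts(\det U)^s$. Apply Bott's theorem to
$K_{X/X_1}\ts S^\alpha V\ts\det V$. Its weight plus $\varrho$ is
$$(\alpha_1+s,\ \alpha_2+s-1,\ \dots,\ \alpha_s+1;\ \ m+s-1,\ \dots,\ s+1,\ s).$$
Since $0\le\alpha_i\le m$, the entries are distinct only if $\alpha_1=m$ and
$\alpha_2=0$. In that case there are $m(s-1)$ inversions, and the direct image is
$\det\sW=(\det E_1)^{-1}$. Moreover
$S^{\lambda/(m)}E_1=S^{\lambda^{(2)}}E_1\ts\det E_1$ and
$\det E=\det V\ts\pi^*\det E_1$. Therefore
$$R\pi_*(K_X\ts S^\lambda E\ts\det E)
=K_{X_1}\ts S^{\lambda^{(2)}}E_1\ts\det E_1\,[-m(s-1)].$$
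We conclude by induction and (\ref{recursion}).
\end{proof}

\begin{proof}[Proof of the sharpness statements in Theorems \ref{main} and \ref{several}]
In Proposition \ref{tower}, $E$ is globally generated and $\det E$ is nef and
big. Apply Lemma \ref{cover}(2), and then Lemma \ref{cover}(1). We obtain a
projective manifold $X$ of dimension $n=\tau_r(\lambda)+\sigma(\lambda)$, a
globally generated bundle $E_0$ and an ample line bundle $A$ with
$$H^{n,\tau_r(\lambda)}(X,S^\lambda E_0\ts A^{|\lambda|})\ne0.$$
The bundle $E=E_0\ts A$ is a quotient of a direct sum of copies of $A$. It is
therefore Griffiths-positive, and $S^\lambda E=S^\lambda E_0\ts A^{|\lambda|}$.

Given an example for $(n,q)$ with $1\le q<n$, take a smooth connected divisor
$D$ so ample that $H^q(X,K_X(D)\ts S^\lambda E)=0$. By adjunction,
$H^{q-1}(D,K_D\ts S^\lambda E)$ surjects onto $H^q(X,K_X\ts S^\lambda E)$. This
gives an example for $(n-1,q-1)$. Also, from any example for $(n,q)$, the bundle
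$E\boxtimes\sO(2)$ on $X\times\P^1$ gives one for $(n+1,q)$. This proves Theorem
\ref{main}(2).

For Theorem \ref{several}, take the product of the manifolds given by
Proposition \ref{tower} for the pairs $(r_a,\lambda^a)$, with the nef and big
line bundle $\bigotimes_a\det E_a$. Apply the K\"unneth formula and then Lemma
\ref{cover} as above.
\end{proof}

\section{Vanishing theorems in arbitrary bidegree}

\begin{lemma}\label{subadditive}
If $S^\nu\C^r$ occurs in $S^\lambda\C^r\ts S^\kappa\C^r$, where $\lambda$ and
$\kappa$ are partitions, then $\tau_r(\nu)\le\tau_r(\lambda)+\tau_r(\kappa)$.
\end{lemma}
\begin{proof}
We may assume that $\lambda$ and $\kappa$ are nonzero. By Theorem
\ref{main}(2), there is an ample $E$ with $H^{n,\tau_r(\nu)}(X,S^\nu E)\ne0$.
This group is a direct summand of
$H^{n,\tau_r(\nu)}(X,S^\lambda E\ts S^\kappa E)$. Apply Theorem \ref{several}.
\end{proof}

\begin{lemma}\label{wedge}
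Let $V=\C^r$. Every irreducible summand of $\Lambda^s(\End V)\ts(\det V)^s$ is
of the form $S^\kappa V$, where $\kappa$ is a partition with
$\tau_r(\kappa)\le s+1$.
\end{lemma}
\begin{proof}
By the Cauchy formula, the summand occurs in
$S^{\alpha'}V\ts S^\alpha V^*\ts(\det V)^s$ for some partition $\alpha$ of $s$.
In a tensor product of two irreducible representations, every highest weight is
the highest weight of either factor plus a weight of the other. Hence
$$\kappa_i\le s+\alpha_i',\qquad\kappa_{r+1-j}\ge s-\alpha_j\ge0.$$
So the term of (\ref{tau}) with index $r+1-j$ is at most
$$\alpha'_{s-\alpha_j+1}+\alpha_j=\#\{i:\alpha_i+\alpha_j>s\}+\alpha_j.$$
Since $|\alpha|=s$, the inequality $\alpha_i+\alpha_j>s$ forces $i=j=1$. Summing
over $j$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allpq}]
By the covering argument at the end of Section 4, we may assume that $E$ is nef
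and $L$ is ample. We use induction on $c=n-p$, for all $\lambda$ at once. Put
$L'=(\det E)^c\ts L$, and let $p+q>n+\tau_r(\lambda)$. By Theorem \ref{zero},
applied to $E$ and $L'$, the group $H^{p,q}(X,S^\lambda E\ts L')$ embeds in
$H^{q+1}(X,\ker\varpi_p)$.

By (\ref{atiyah}), $\ker\varpi_p$ is filtered with quotients
$$\Om_X^{p+s}\ts\Lambda^s(\End E)\ts S^\lambda E\ts L',\qquad1\le s\le c.$$
By Lemmas \ref{subadditive} and \ref{wedge}, each quotient is a direct sum of
bundles
$$\Om_X^{p+s}\ts S^\nu E\ts(\det E)^{c-s}\ts L,\qquad
\tau_r(\nu)\le\tau_r(\lambda)+s+1.$$
We have $(p+s)+(q+1)>n+\tau_r(\nu)$, so $H^{q+1}$ of these bundles vanishes by
induction. This proves the first assertion. The assertion on tensor products
follows from Lemma \ref{subadditive}.
\end{proof}

\begin{example}
Let $a\ge1$, $c\ge0$ and $k=a+2c$. Let $G$ be the Grassmannian with
$\operatorname{rk}U=k$ and $\operatorname{rk}V=2$, so that $n=2k$. Then $V$ is
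nef and $L=\det U^*$ is ample. Put $\sF=S^aV\ts(\det V)^c\ts L$. Since
$\Lambda^cT_G$ contains $S^cV\ts\Lambda^cU^*$, the bundle $\Lambda^cT_G\ts\sF$
contains the summand $S^{(k,c)}V\ts S^{(k,c)'}U^*$ of $\Lambda^{k+c}T_G$. By
Lemma \ref{invariant},
$$H^{n-c,\,k-c}(G,\sF)\ne0.$$
Here $p+q-n=a=\tau_2(a,0)$. So for symmetric powers in rank two, Theorem
\ref{allpq} is sharp for every value of $n-p$. Since $\tau_2(a+1,1)=0$, the same
example shows that the exponent $n-p$ cannot be replaced by $n-p-1$.
\end{example}

\section{Nakano-positivity of Schur powers}

\begin{proof}[Proof of Corollary \ref{nakano}]
Griffiths-positive bundles are ample, so (1) implies (2). If
$\tau_r(\lambda)\ge1$, then Theorem \ref{main}(2) gives a Griffiths-positive $E$
with $H^{n,1}(X,S^\lambda E)\ne0$. By Nakano's vanishing theorem, $S^\lambda E$
then has no Nakano-positive metric. So (2) implies (3).

The largest term in the sum defining $\tau_r(\lambda)$ is the one with $j=r$.
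It vanishes if and only if $\lambda_{\lambda_r+1}\le\lambda_r$. Hence (3) is
equivalent to (4).

The remaining implication combines Demailly's construction \cite{D} with
Berndtsson's theorem. Assume (4), and put
$$\mu_i=\lambda_i+\#\{j\le r:\lambda_j<\lambda_i\}-\#\{j\le r:\lambda_j>\lambda_i\}.$$
Then $\mu$ is a nonzero partition whose first $r$ entries drop at the same
places as those of $\lambda$. Let $\pi:Y\to X$ be the corresponding partial flag
bundle of an ample bundle $E$. It embeds in $\P((S^\mu E)^*)$. The restriction
$L_\mu$ of $\sO(1)$ is ample, because $S^\mu E$ is ample. The line bundle
$K_{Y/X}\ts L_\mu$ has weight $\lambda$, so
$$\pi_*(K_{Y/X}\ts L_\mu)=S^\lambda E.$$
By \cite{B}, Theorem 1.2, for a smooth projective fibration the direct image of
the relative canonical bundle twisted by a positive line bundle is
Nakano-positive. This gives (1).
\end{proof}

\end{document}
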